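\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbb B}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Heis}{\mathbb H}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\lap}{\lessapprox}
\DeclareMathOperator{\lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diff}{diff}
\DeclareMathOperator{\Sq}{Sq}

\title[Lipschitz homotopy groups]{Vanishing and nonvanishing of the Lipschitz homotopy groups of the Heisenberg group $\Heis^n$}
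\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy

\begin{abstract}
For $n\geq 2$ we show that $\pi_k^{\lip}(\Heis^n)=0$ if and only if $k<n$ or $n+2\leq k\leq 2n-2$. This answers a question of Wenger and Young and disproves a conjecture of Haj{\l}asz.
\end{abstract}

\maketitle

\section{Introduction}

Admitting only Lipschitz maps and Lipschitz homotopies in the definition of the homotopy groups of a metric space $X$, one obtains the groups $\pi_k^{\lip}(X)$ of DeJarnette, Haj{\l}asz, Lukyanenko and Tyson \cite{DHLT}. For the Heisenberg group with the Carnot--Carath\'eodory metric, the cases settled so far are, to my knowledge, the following (compare the list in \cite{HMS}):
$$
\pi_k^{\lip}(\Heis^n)
\left\{
\begin{array}{cccc}
=0      & \mbox{if} & 1\leq k<n            & \text{\cite{WY1}},\\
=0      & \mbox{if} & n=1,\ k\geq 2        & \text{\cite{WY2}},\\
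\neq 0  & \mbox{if} & k=n                  & \text{\cite{BF}},\\
\neq 0  & \mbox{if} & n\geq 2,\ k=n+1      & \text{\cite{H}},\\
\neq 0  & \mbox{if} & n\text{ even},\ k=2n-1 & \text{\cite{HST}}.
\end{array}
\right.
$$
We settle all the remaining cases.

\begin{theorem}
\label{main}
Let $n\geq 2$ and $k\geq 1$. Then $\pi_k^{\lip}(\Heis^n)=0$ if and only if $k<n$ or $n+2\leq k\leq 2n-2$.
\end{theorem}

Wenger and Young \cite{WY2} proved that for $n+2\leq k\leq 2n-2$, a composition of Lipschitz maps $\Sph^k\to\Sph^n\to\Heis^n$ has a Lipschitz extension to the ball. They asked whether the whole group vanishes in this range. Haj{\l}asz \cite{H} conjectured, on the contrary, that $\pi_k(\Sph^n)\neq0$ implies $\pi_k^{\lip}(\Heis^n)\neq 0$. Since $\pi_{n+2}(\Sph^n)=\Z_2$, Theorem~\ref{main} shows that the conjecture fails for every $n\geq4$, starting with $\pi_6^{\lip}(\Heis^4)=0$. It holds for $n\leq 3$ and for $k\geq 2n-1$.

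The vanishing comes with a linear estimate. Its proof also identifies the spheres of dimensions $n$ and $n+1$ that can be filled.

\begin{theorem}
\label{ext}
Let $n\geq2$, $n\leq k\leq 2n-2$, and let $f:\Sph^k\to\Heis^n$ be Lipschitz. If $k\leq n+1$, assume that $\beta\circ f$ is null-homotopic for every continuous $\beta:f(\Sph^k)\to\Sph^n$. Then $f$ has an extension $F:\B^{k+1}\to\Heis^n$ with $\lip F\leq C(n)\lip f$.
\end{theorem}

The assumption for $k\leq n+1$ is necessary, by the argument of \cite{H}. That paper also leaves open whether $\pi_n^{\lip}(\Heis^n)$ has torsion.

\begin{corollary}
\label{tors}
The group $\pi_n^{\lip}(\Heis^n)$ is torsion free for $n\geq2$, and $\pi_{n+1}^{\lip}(\Heis^n)$ has exponent $2$ for $n\geq3$.
\end{corollary}

As in \cite{WY2}, which builds on an example of Kaufman \cite{Ka}, we prove Theorem~\ref{ext} by extending $f$ to a ball with holes and iterating. To produce the holes we restrict $f$ to the cells of dimensions $n$ and $n+1$ of a fine grid. The dimension argument of \cite{H} lets us assign $n$-cycles to these restrictions. We cut the cycles, respecting the linear relations among them, into very small cycles and a polyhedral remainder. The small cycles become the holes. The remainder lies in a variant of the Edwards--Walsh complexes \cite{Wa,Dr}, built over a hyperbolic filling \cite{BP} of $\Heis^n$, so we carry out the induction on $k$ for such complexes as well. Approximation at many scales is used in the spirit of Young \cite{Y}, and rounding in the spirit of \cite{CDMW}.

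The nonvanishing for $k\geq 2n-1$ comes from generalized Whitehead products of maps with distant images, an idea related to \cite{BM}. Reaching every degree requires Theorem~\ref{ext}.

\section{Preliminaries}

Throughout, $n\geq2$, $\Heis=\Heis^n$, and $C,c>0$ depend only on $n$ unless stated otherwise. We identify $\Sph^j$ with $\partial[0,1]^{j+1}$. The {\em size} $|g|$ of a map defined on a cube, or on its boundary, is its Lipschitz constant times the side length.

We often use the following consequence of simplicial approximation. If an extension problem for maps between finite polyhedra has a continuous solution, then it has one whose Lipschitz constant is bounded in terms of the polyhedra and the Lipschitz constant of the data. This remains true if subpolyhedra are required to go to prescribed subpolyhedra.

\subsection{Complexes over the Heisenberg group}
Fix a maximal $1$-separated set $V\subset\Heis$. The vertices of the simplicial complex $Y$ are the pairs $v=(x_v,r_v)$, where the {\em height} $r_v$ is an integer power of $2$ and $x_v$ lies in the dilate of $V$ by $r_v$. A finite set of vertices spans a simplex if any two of them satisfy
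$$
r_v\leq 2r_w,\qquad d(x_v,x_w)\leq 10(r_v+r_w).
$$
Since $\Heis$ is doubling, $Y$ has bounded degree. Give each $v$ a {\em parent} $\hat v$ with $r_{\hat v}=2r_v$ and $d(x_v,x_{\hat v})\leq 2r_v$, and order the vertices. We make both choices invariant under dilation by $2$. A nonempty full subcomplex $T\subset Y$ is {\em admissible} if it contains the parents of its vertices. Its vertices of height at least $s$ span an admissible complex $T_{\geq s}$.

For a finite set $F$ of vertices, let $s$ be the least power of $2$ that is at least $r_v$ and $d(x_v,x_w)$ for all $v,w\in F$. Let $\langle F\rangle$ be spanned by $F$ and its ancestors of height at most $s$. The vertices of height $s$ span a simplex, and the link of a lowest vertex $v$ with $r_v<s$ is a cone with apex $\hat v$. Removing vertices from the bottom, we see that $\langle F\rangle$ is contractible. It increases with $F$, lies in every admissible complex containing $F$, and has bounded combinatorial diameter if $F$ does.

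Extend the height affinely to a function $r$, and let $r_\sigma$ be its minimum on a simplex $\sigma$. We give $T$ the length metric obtained by multiplying the combinatorial length element by $r$. Joining vertices through their ancestors shows that $d(v,w)$ is comparable to $d(x_v,x_w)+|r_v-r_w|$. Hence the completion is $\overline T=T\cup\partial T$, where $\partial T$ is a closed subset of $\Heis$, with a comparable metric and with $r=0$. In particular $\partial Y=\Heis$.

Next we replace the simplices of dimension greater than $n$. Put $K(\sigma)=\sigma$ if $\dim\sigma\leq n$, and $K(J)=\bigcup_{\sigma\subset J}K(\sigma)$ for a subcomplex $J$. If $\dim\sigma>n$, obtain $K(\sigma)$ from $K(\partial\sigma)$ by attaching finitely many cells of dimensions $n+3,\dots,2n-1$ so that
$$
\pi_i(K(\sigma))=0\quad\text{for } n+2\leq i\leq 2n-2.
$$
We use one model for all ordered simplices of a given dimension, and realize it as a polyhedron by means of simplicial mapping cones. The $(n+2)$-skeleton of $K(J)$ is $J^{(n)}$. Fix a piecewise linear map $q:K(Y)\to Y$, defined on the models, which is the identity on $Y^{(n)}$ and sends $K(\sigma)$ into $\sigma$. Using $r\circ q$ as the height, we metrize $K(T)$ as above. Its completed skeleta are
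$$
X_T^l=K(T)^{(l)}\cup\partial T\quad (l\geq n),\qquad X_T=X_T^n=X_T^{n+2}\subset\overline T.
$$
All inclusions among these spaces are uniformly bi-Lipschitz. Since there are finitely many local models,
\begin{equation}
\label{small}
\text{a sphere $g$ with $|g|\leq c\max (r\circ g)$ has an extension of size at most $C|g|$.}
\end{equation}

\begin{lemma}
\label{stable}
Let $n+2\leq j\leq 2n-2$, and let $J\subset Y$ satisfy $H_{j+1}(J;\Z)=H_j(J;\Z_2)=0$. Then $q_*:\pi_j^s(K(J))\to\pi_j^s(J)$ is injective. If $J$ is contractible, then $\pi_j(K(J))=0$.
\end{lemma}

\begin{proof}
The mapping cone $C_q$ of $q:K(J)\to J$ is the pointed homotopy colimit of the suspensions of the $K(\sigma)$. So there is a spectral sequence \cite[XII.5]{BK}
$$
E^2_{p,i}=\operatorname{colim}_p\big(\sigma\mapsto\pi_i^s(K(\sigma))\big)\Longrightarrow\pi^s_{p+i+1}(C_q),
$$
where $\operatorname{colim}_p$ is the derived colimit over the simplices of $J$. For $i\leq 2n-2$, Freudenthal's theorem shows that the functor vanishes unless $i\in\{n,n+1\}$. In these degrees it is the group of cycles $Z_n(\sigma;\Gamma)$, with $\Gamma=\Z$ or $\Z_2$ respectively. The acyclic resolution $\dots\to C_{n+2}(\sigma;\Gamma)\to C_{n+1}(\sigma;\Gamma)$ gives $E^2_{p,i}=H_{n+1+p}(J;\Gamma)$ for $p\geq1$. Thus $\pi^s_{j+1}(C_q)=0$. If $J$ is contractible, then $K(J)$ is $(n-1)$-connected, so $\pi_j(K(J))=\pi_j^s(K(J))=0$.
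\end{proof}

\begin{lemma}
\label{basic}
Let $T$ be admissible.

{\rm (a)} There is a $C$-Lipschitz map $\Theta:\overline T\times[0,\infty)\to\overline T$ such that $\Theta(p,0)=p$ and $r(\Theta(p,s))$ is comparable to $r(p)+s$.

{\rm (b)} Let $n\leq i\leq 2n$. Let $g$ be a $C$-Lipschitz map, of height at most $C$, from a finite complex of unit cubes of dimension at most $i$ into $\overline T$ or $X_T^l$. Then $g$ is $C'$-Lipschitz homotopic to a map into the completed $i$-skeleton. The homotopy moves points a bounded combinatorial distance. It is stationary on $g^{-1}(\partial T)$ and on every subcomplex already mapped into that skeleton.

{\rm (c)} If $j\leq n$, every $1$-Lipschitz map $g:\partial[0,1]^j\to X_T^l$ has a $C$-Lipschitz extension $G$ to the cube. For maps into $X_T$ we can arrange that $r(G(x))\geq c\dist(x,\partial[0,1]^j)$.
\end{lemma}

\begin{proof}
(a) Let $b_v$ be the barycentric coordinates and $u=2(r(p)+s)$. For the vertices $v$ of $T$ and a large $C$ consider the weights
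$$
(r(p)-s)_+\,b_v(p)+\frac su\,\big(Cr_v-d(p,v)\big)_+\big(1-|\log_2(r_v/u)|\big)_+.
$$
They are uniformly Lipschitz, and their sum is comparable to $u$. They are supported on vertices of height comparable to $u$ within distance $Cu$ of $p$. After normalization they define a map into the complex whose simplices are the sets $F$ of vertices of $T$ of some bounded combinatorial diameter. Retract this complex onto $T$, simplex by simplex, sending $F$ into $\langle F\rangle$.

(b) Take a Whitney triangulation of $\{r\circ g>0\}$ by simplices of finitely many shapes, with diameters comparable to $r\circ g$. Each is mapped into a subcomplex with boundedly many cells. Perform cellular approximation simplex by simplex, leaving alone those already mapped into the $i$-skeleton. After rescaling, the Lipschitz constants are uniform.

(c) By \eqref{small} and (b) we may assume that $g$ maps into $X_T$ and has height at most $C$. Use $\Theta(g(x),s)$, $0\leq s\leq1$, on a collar, cap it off in a complex $\langle F\rangle$, and apply (b).
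\end{proof}

\subsection{Weak classes}
Call a compact set $Z\subset X_Y$ {\em thin} if its topological dimension is at most $n$. The next lemma is the key observation of \cite{H}.

\begin{lemma}
\label{thin}
A Lipschitz image in $X_Y$ of a compact polyhedron of dimension at most $n+2$ is thin.
\end{lemma}

\begin{proof}
The part lying in $\Heis$ has $\cH^{n+2}$-measure zero, because $\Heis$ is purely $(n+2)$-unrectifiable \cite{AK,Ma}. Such a set has topological dimension at most $n$; this is Gromov's theorem \cite[3.1.A]{Gr} in the form stated in \cite[Lemma~2.1]{H}. The rest lies in countably many $n$-simplices, and the countable sum theorem \cite{HW} applies.
\end{proof}

Finite unions of thin sets are thin. If $Z$ is thin, then maps from closed subsets of $Z$ to $\Sph^n$ extend to $Z$, and $[Z,\Sph^n]=\check H^n(Z)$ by Hopf's theorem \cite{HW}. For $j\in\{n,n+1\}$ with $j\leq2n-2$, put
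$$
\Gamma_j=\pi_j(\Sph^n),\qquad W_j(Z)=\operatorname{Hom}(\check H^n(Z),\Gamma_j).
$$
Thus $\Gamma_n=\Z$ and $\Gamma_{n+1}=\Z_2$. By the extension property, $Z\subset Z'$ gives an inclusion $W_j(Z)\subset W_j(Z')$. Let $W_j(T)$ be the union of these groups over all thin $Z\subset X_T$. Infinite sums are understood pointwise on $\check H^n(Z)$. If the terms are carried by subsets of $Z$ whose diameters tend to zero, only finitely many are nonzero at a given $\beta$.

A map $g:\Sph^j\to Z$ has the {\em weak class} $w(g):\beta\mapsto[\beta\circ g]$. If $Z$ is a finite $n$-complex, then $W_j(Z)=Z_n(Z;\Gamma_j)$. If $Z$ is also $(n-1)$-connected, then $w:\pi_j(Z)\to W_j(Z)$ is an isomorphism. By Lemmas~\ref{thin} and~\ref{basic}(b), $w$ defines a homomorphism $\pi_j^{\lip}(X_T^l)\to W_j(T)$. If Lipschitz maps $g,G$ on a complex agree on its $(j-1)$-skeleton, we write $\diff(g,G)$ for the cochain that assigns to a $j$-cell $e$ the weak class of the sphere $g|_e\cup G|_e$.

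Let $|z|_p$ be the infimum of the sizes of the maps $([0,1]^j,\partial[0,1]^j)\to(X_T,p)$ with weak class $z$. Allowing maps into $X_T^l$ changes it by at most a constant factor. Adding paths and packing cubes, we get
\begin{equation}
\label{pack}
|z|_p\leq C\big(|z|_{p'}+d(p,p')\big),\qquad
\Big|\sum z_i\Big|_p^j\leq C\sum|z_i|_p^j.
\end{equation}
In particular $|b\,\partial\sigma|_v^j\leq C|b|r_\sigma^j$ for an $(n+1)$-simplex $\sigma$, a vertex $v$ of $\sigma$, and $b\in\Gamma_j$. Here $|b|\in\{0,1\}$ if $j=n+1$.

\begin{lemma}
\label{tree}
Let $\rho$ be a power of $2$. Let $\cF$ be a set of vertices of $T$ of height at most $\rho$, within distance $C\rho$ of $p$, which contains the parents of its elements of height less than $\rho$. Then for $z_u\in W_j(T)$ and every $\kappa>0$,
$$
\Big|\sum_{u\in\cF}z_u\Big|_p^j\leq C_\kappa\sum_{u\in\cF}(\rho/r_u)^\kappa\big(|z_u|_u+r_u\big)^j.
$$
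\end{lemma}

\begin{proof}
Fix a large integer $b$. To each $v\in\cF$ of height $\rho2^{-bi}$, $i\geq0$, assign a cube of volume $C_\kappa\sum(r_v/r_u)^\kappa(|z_u|_u+r_u)^j$, the sum being over $v$ and its descendants in $\cF$. The cubes of the descendants $b$ levels below $v$ have total volume at most $2^{-b\kappa}$ times this. If $b$ and then $C_\kappa$ are large, they can be placed in the cube of $v$ with disjoint doubles, together with cubes carrying uniformly Lipschitz representatives of $z_v$ and of the $z_u$ on the intermediate levels. Map the collars to connecting paths, and the rest to $v$. Repeating this in every cube gives a uniformly Lipschitz map with the required class. Combine the top cubes by \eqref{pack}.
\end{proof}

Call a Lipschitz map $f$ on $\Sph^k$ {\em null} if either $k\geq n+2$, or $k\leq n+1$ and $w(f)=0$. This is the hypothesis of Theorem~\ref{ext}. Most of our work goes into the following version of that theorem.

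\begin{proposition}
\label{model}
Let $n\leq k\leq2n-2$ and let $T$ be admissible. Every null map $f:\Sph^k\to X_T^k$ with $|f|\leq1$ has a $C$-Lipschitz extension $[0,1]^{k+1}\to X_T^{k+1}$. If $k=n$, the extension can be chosen so that, for $0<s\leq1$, its image is covered by $Cs^{\gamma-n-1}$ balls of radius $s$. Here $\gamma=\gamma(n)\in(0,1]$.
\end{proposition}

By Lemma~\ref{basic}(b), the proposition gives the same extension property within $X_T^l$ for $l>k$. The proof is by induction. From now on we fix $k$ and assume the proposition in all lower dimensions.

\section{Splitting of cochains}

Let $R$ be a large power of $2$, and let $M=\partial[0,R]^{k+1}$ be divided into unit cubes. Put
$$
\tau=R^{-(k+2)^2},\qquad\eta=\tau^{n+2},\qquad\eps=\eta^2.
$$
We write $a\lap b$ if $a\leq C_tR^tb$ for every $t>0$.

In this section $j\in\{n,n+1\}$, $j\leq k$, and $T_0\subset T$ are admissible, with $T_0=T_{\geq1}$ if $j=n$. We are given a null map $g:M\to X_T^k$ and a map $G:M^{(j)}\to X^k_{T_0}$. They agree on $M^{(j-1)}$ and have Lipschitz constants $\lap1$. Let $y=\diff(g,G)$. When $j=k$, the coboundary of a $j$-cochain means its sum over $M$. With this convention, $\delta y$ always takes values in $W_j(T_0)$.

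A {\em fine family} consists of at most $R^C$ cocycles $z_a\in C^j(M;W_j(T))$, vertices $p_a\in T$ of height $\eps$, and subcomplexes $L_a\supset M^{(j-1)}$, with the following properties.
\begin{enumerate}
\item[(F1)] The cocycle $z_a$ vanishes on $L_a$. For every $j$-cell $e$ we have $|z_a(e)|_{p_a}\leq\tau$ and $\sum_a|z_a(e)|_{p_a}^j\lap1$.
\item[(F2)] For every cell $e$ of dimension $i\leq n+1$, the points $p_a$ with $e\not\subset L_a$ are within distance $\lap1$ of $g(e)$. For $\eps\leq s\leq1$ they are covered by $\lap s^{-i}$ balls of radius $s$.
\item[(F3)] If $j=n$, then for every $\beta$ the integer cocycle $e\mapsto z_a(e)(\beta)$ has vanishing $\Sq^2$ in $H^{n+2}(M,L_a;\Z_2)$.
\end{enumerate}
Let $T_0\subset T_1\subset T$ be admissible. We say that $y$ {\em splits over} $T_1$ if $y=y_0+\sum z_a$, where $(z_a)$ is a fine family and each nonzero $y_0(e)$ is represented by a sphere in $X_{T_1}$ of size $\lap1$ within distance $\lap1$ of $G(e)$.

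Condition (F3) will come from the following observation.

\begin{lemma}
\label{sq}
Let $j=n$, and let $p$ be a vertex of height $\eps$. Let $S$ be a map to $\Sph^n$ from a thin set carrying the values of $y$, constant outside $B(p,C\eps)$. Let $L(p)$ consist of the closed cells whose images under $g$ miss $B(p,C'\eps)$, with $C'$ large. Then the cocycle $e\mapsto y(e)(S)$ vanishes on $L(p)$, and its $\Sq^2$ is zero in $H^{n+2}(M,L(p);\Z_2)$.
\end{lemma}

\begin{proof}
The map $G$ has height at least $1$, so it misses the ball and $L(p)\supset M^{(n-1)}$. Deform $g|_{M^{(n+2)}}$ to a map $\tilde g$ into $X_T$ by Lemma~\ref{basic}(b). Its image is thin, so $S$ extends to it, still constant outside $B(p,C\eps)$. The map $S\circ\tilde g$ is constant on $L(p)\cap M^{(n+2)}$, and our cocycle is the pullback of the generator of $H^n(\Sph^n)$. Its $\Sq^2$ therefore vanishes on $M^{(n+2)}$. Restriction to this skeleton is injective on $H^{n+2}$.
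\end{proof}

\begin{lemma}
\label{expand}
Let $T'\subset T$ be admissible, $D=\dist(\cdot,T')$, and $Z\subset X_T$ thin. Call $t\mapsto\Theta(p,tD(p))$, $0\leq t\leq1$, the {\em track} of $p$. There are continuous maps $P:Z\to X_T$ and $S_\sigma:Z\to\Sph^n$, indexed by the $(n+1)$-simplices of $T$, such that
\begin{equation}
\label{exp}
z=P_*z+\sum_\sigma z(S_\sigma)\,\partial\sigma\qquad\text{for } z\in W_j(Z).
\end{equation}
The map $P$ fixes $Z\cap\overline{T'}$ and sends any other point into the smallest simplex containing the end of its track. The map $S_\sigma$ is constant outside $B(\sigma,Cr_\sigma)\setminus\overline{T'}$. It is constant everywhere unless the track of some point of $Z\setminus\overline{T'}$ meets a simplex containing $\sigma$.
\end{lemma}

\begin{proof}
The tracks form a homotopy $H$ on $Z\times[0,1]$, a space of dimension at most $n+1$. By the extension property for maps to spheres, we can push $H$ out of the open simplices of dimension greater than $n+1$, in descending order. In the same way we then push $H(\cdot,1)$ out of the open $(n+1)$-simplices. Points stay in their closed simplices, so $H$ remains continuous. Put $P=H(\cdot,1)$.

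Let $J$ be the union of the smallest simplices containing points of tracks. The set $N=Z\cup J^{(n)}$ is thin, and $\check H^{n+1}(N\cup J^{(n+1)},N)$ is the direct sum of copies of $\Z$ indexed by the $(n+1)$-simplices of $J$. Pull back the generator of $\sigma$ by $H$. This gives a class in $\check H^{n+1}(Z\times[0,1],Z\times\{0,1\})=\check H^n(Z)$, defined relative to the complement of $B(\sigma,Cr_\sigma)\setminus\overline{T'}$. Let $S_\sigma$ represent it. With a suitable choice of sign, naturality of the coboundary gives
$$
\beta|_Z-P^*\beta=\sum_\sigma\beta(\partial\sigma)S_\sigma\qquad\text{for }\beta\in\check H^n(N).
$$
The sum is finite, and applying $z$ gives \eqref{exp}.
\end{proof}

We need to make generic choices that are good for all cells of $M$ at once, without losing a factor equal to their number.

\begin{lemma}
\label{select}
Let $\xi_v=(\xi_v^1,\dots,\xi_v^m)$ be countably many independent nonnegative random vectors with $\mathbb E\xi_v^i\leq a_v^i$. Suppose that $\sum_va_v^i\leq b$ for all $i$, and $\sum_ia_v^i\leq b/m$ for all $v$. Then for some outcome, $\sum_i\xi_v^i\leq2\sum_ia_v^i$ for all $v$, and $\sum_v\xi_v^i\leq5b$ for all $i$.
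\end{lemma}

\begin{proof}
Condition each $\xi_v$ on the first inequality, which has probability at least $1/2$. Then $\sum_v\xi_v^i$ has mean at most $2b$ and variance at most $4b^2/m$. By Chebyshev's inequality, it exceeds $5b$ with probability at most $4/(9m)$.
\end{proof}

Call an admissible complex $T_0$ {\em sparse} if there is a set $E\subset X_{T_0}$ with $\#E\lap R^k/\eta$ such that every vertex $v$ with $r_v<c\eps$ is within distance $Cr_v$ of $E$. For example, $T_{\geq1}$ is sparse.

\begin{lemma}
\label{split1}
If $T_0$ is sparse, then $y$ splits over a sparse complex $T_1$, with new constants in the definition of sparseness.
\end{lemma}

\begin{proof}
Represent the nonzero values $y(e)$ by $1$-Lipschitz maps $y_i:[0,\Lambda]^j\to X_T$, $1\leq i\leq m\leq CR^k$, constant on the boundary. By \eqref{small} and Lemma~\ref{basic}(b), we can take a power of two $1\leq\Lambda\lap1$ that also bounds their heights and their distances to $G(e)$. Let $\mu_i$ be the image of Lebesgue measure under $y_i$. Let $\mu$ be the sum of the $\mu_i$ and of masses $\eta$ at the points of the set $E$ for $T_0$. Its total mass is $\lap R^k$.

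\smallskip\noindent
{\em Step 1: a stopping time.} Let $A$ be a large constant. Call a vertex $v\in T$ {\em heavy} if $r_v\geq\eps/A$ or if the closed ball $B(v,Ar_v)$ has $\mu$-measure at least $\eta$. The heavy vertices span an admissible complex $T'\supset T_0$.

This complex is sparse. Indeed, the atoms of mass at least $\eta$ lie in $X_{T'}$. By compactness, the balls $B(v,Ar_v)$ of measure at least $\eta$ that contain no such atom have radii bounded below. Choose a maximal disjoint family of them, starting with the smallest. Its centers and the atoms form the required set, which we now call $E$.

Let $\cL$ be the set of vertices that are not heavy but have a heavy parent, and put $B_v=B(v,Ar_v/8)$ for $v\in\cL$. Then $\mu(B_v)<\eta$. No heavy vertex of height at most $r_v/2$ lies in $B(v,Ar_v/2)$, since its ball would be contained in that of $v$. Hence intersecting balls $B_v$ have comparable radii, and the $B_v$ have bounded overlap.

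Use the notation of Lemma~\ref{expand}. A point outside $\overline{T'}$ lies in a simplex with a vertex that is not heavy, or is a limit of such vertices. Passing to the last ancestor that is not heavy, we find $v\in\cL$ such that the point and all simplices meeting its track lie in the open ball $B(v,A_0r_v)$. Here $A_0$ does not depend on $A$. On $B(v,2A_0r_v)$ the function $r+D$ is comparable to $r_v$, by the preceding paragraph. We take $A$ so large in terms of $A_0$ that the constructions of Steps 3 and 4 associated with $v$ take place in $B_v$.

\smallskip\noindent
{\em Step 2: walls.} Let $\gamma$ be as in Proposition~\ref{model} if $j=n+1$, let $\gamma=1$ if $j=n$, and put $\kappa=\gamma/2$. For radii $t_v\in[A_0r_v,2A_0r_v]$ set
$$
\Delta(p)=\inf_{v\in\cL}|d(p,v)-t_v|,\qquad \nu_i(v)=\int_{B_v}(r_v/\Delta)^\kappa\,d\mu_i.
$$
If $t_v$ is uniformly distributed, then $\xi_v^i=\int_{B_v}(r_v/|d(\cdot,v)-t_v|)^\kappa\,d\mu_i$ has mean at most $C\mu_i(B_v)$. Moreover, $\nu_i(v)\leq C\mu_i(B_v)+C\sum\xi^i_{v'}$, where the sum is over the $B_{v'}$ meeting $B_v$. By Lemma~\ref{select} we can choose the radii so that
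\begin{equation}
\label{nu}
\sum_v\nu_i(v)\leq C\Lambda^j,\qquad\sum_i\nu_i(v)\leq C\eta.
\end{equation}
Enumerate $\cL$, and let $U_v$ be the open ball $B(v,t_v)$ with the earlier ones removed. These sets partition an open set $U\supset\overline T\setminus\overline{T'}$.

\smallskip\noindent
{\em Step 3: small spheres.} Tile $\{x:y_i(x)\in U,\ \Delta(y_i(x))>0\}$ by the maximal dyadic cubes $Q$ whose sides satisfy $\ell_Q\leq c\min_Q\Delta\circ y_i$. On $Q$, the function $\Delta\circ y_i$ is comparable to $\ell_Q$. Extend $y_i|_{\partial Q}$ to a $C$-Lipschitz map $F_Q:Q\to X_T$, using Lemma~\ref{basic}(c) if $j=n$, and Proposition~\ref{model} in dimension $n$ if $j=n+1$. In either case, for $s\leq C\ell_Q$,
\begin{equation}
\label{cover}
F_Q(Q)\cap\{r\leq Cs\}\ \text{ is covered by $C(\ell_Q/s)^{j-\gamma}$ balls of radius $s$.}
\end{equation}
Let $F_i$ be the $C$-Lipschitz map equal to $F_Q$ on each $Q$ and to $y_i$ elsewhere. Let $y_Q$ be the sphere $y_i|_Q\cup F_Q$. If $c$ is small, the $\ell_Q$-neighborhood of its image lies in a single $U_v$, and we write $Q\to v$. The union $Z$ of the images of all $y_i$ and $F_i$ is thin. Changing $y_i$ on one cube after another gives maps into $Z$ that converge uniformly to $F_i$, so
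$$
w(y_i)=w(F_i)+\sum_Qw(y_Q).
$$

\smallskip\noindent
{\em Step 4: the pieces.} Apply Lemma~\ref{expand} to $Z$. Write $\sigma\to v$ if the barycenter of $\sigma$ lies in $U_v$, and put
$$
\Pi_vz=\sum_{\sigma\to v}z(S_\sigma)\,\partial\sigma.
$$
Then $z=P_*z+\sum_v\Pi_vz$. For $Q\to v$, formula \eqref{exp} gives
$$
\Pi_vw(y_Q)=w(y_Q)-P_*w(y_Q)-\sum_{\sigma\not\to v}w(y_Q)(S_\sigma)\,\partial\sigma.
$$
The cycle $P_*w(y_Q)$ is carried by boundedly many simplices of height comparable to $r_v$. It therefore bounds a chain in a complex $\langle F\rangle$, with at most $C$ times its $\ell^1$ norm. Consequently
\begin{equation}
\label{piece}
\Pi_vw(y_i)=\sum_{Q\to v}w(y_Q)+\sum_\sigma c_\sigma\,\partial\sigma.
\end{equation}
The coefficients $c_\sigma$ come from these chains, from the numbers $w(F_i)(S_\sigma)$ with $\sigma\to v$, and from the numbers $w(y_Q)(S_\sigma)$ for which exactly one of $Q\to v$ and $\sigma\to v$ holds. A number of the last kind vanishes unless $r_\sigma\geq c\ell_Q$.

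Let $\cF$ consist of the vertices $u$ of height at most $Cr_v$ that are within distance $Cr_u$ of a point $F_i(x)$ with $y_i(x)\in U\cap B(v,Cr_v)$. Each nonzero term of \eqref{piece} lies within distance $Cr_u$ of some $u\in\cF$ whose height is comparable to $\ell_Q$ or $r_\sigma$, respectively. For the terms $w(y_Q)$ this uses \eqref{small}.

We count the vertices of $\cF$ of height $s$. The points $x$ with $\Delta(y_i(x))\leq s$ account for at most $Cs^{-j}\mu_i(B_v\cap\{\Delta\leq Cs\})$ of them, as one sees by taking an $s$-net of these points. The other points lie in cubes with $\ell_Q\geq cs$, where \eqref{cover} applies. Summing over $s$ and using $0<\kappa<\gamma$, we obtain
$$
\sum_{u\in\cF}(r_v/r_u)^\kappa r_u^j+\sum_{Q\to v}(r_v/\ell_Q)^\kappa\ell_Q^j\leq C\nu_i(v).
$$
Put $\lambda_i(v)=|\Pi_vw(y_i)|_v^j+r_v^j$ if $\Pi_vw(y_i)\neq0$, and $\lambda_i(v)=0$ otherwise. Lemma~\ref{tree} gives
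\begin{equation}
\label{lam}
\lambda_i(v)\leq C\nu_i(v)+C\sum_\sigma|c_\sigma|\,(r_v/r_\sigma)^\kappa r_\sigma^j.
\end{equation}
We claim that $P$ and the $S_\sigma$ can be chosen so that
\begin{equation}
\label{lam2}
\sum_v\lambda_i(v)\leq C\Lambda^j,\qquad\sum_i\lambda_i(v)\leq C\eta.
\end{equation}
If $j=n+1$, then $|c_\sigma|\leq1$. Hence $\lambda_i(v)\leq C\nu_i(v)$, and the claim follows from \eqref{nu}.

\smallskip\noindent
{\em Step 5: the coefficients when $j=n$.} We carry out the deformation in Lemma~\ref{expand} by Federer--Fleming projections \cite{FF}. For each $i$ consider the following parametrized sets:
\begin{enumerate}
\item[(i)] the tracks of the $F_Q$, and the parts of the tracks of the $y_i|_Q$ of height at least $c\ell_Q$;
\item[(ii)] the ends of the tracks of the $F_Q$ and of the $y_i|_Q$;
\item[(iii)] the homotopy of Lemma~\ref{basic}(b) from $\Theta(y_i,D\circ y_i)$ to a $C$-Lipschitz sphere $u_i$ in $X_T$.
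\end{enumerate}
We measure (i) and (iii) by combinatorial $(n+1)$-volume and (ii) by combinatorial $n$-volume, counting multiplicities and using weights. A point of height $r$ has weight $(r_v/r)^\kappa r^n$ in (i), where $Q\to v$, and weight $r^n$ in (ii) and (iii). Points keep their weights during the deformation.

For a cube $Q\to v$, the part of (i) at heights comparable to $s$ has weighted volume at most $C(r_v/s)^\kappa\ell_Q^n\min(1,s/\ell_Q)$, by Lemma~\ref{basic}(a),(c). Thus $Q$ contributes at most $C(r_v/\ell_Q)^\kappa\ell_Q^n$ to (i) and (ii). The homotopy (iii) is stationary except on Whitney simplices that meet $\{D\circ y_i>0\}$, and its weighted volume near $U_v$ is at most $C\mu_i(B_v)$. So the weighted volume associated with $i$ and $v$ is at most $C\nu_i(v)$.

Project radially in the simplices of dimension greater than $n+1$, in descending order, from independent random centers in the middle thirds of the simplices. Almost surely the centers avoid all tracks of $Z$ and the homotopies (iii). A projection multiplies the weighted volumes in its simplex by at most $C$ in expectation. By \eqref{nu}, Lemma~\ref{select} applies in each dimension. It lets us increase by at most a constant factor both the total for each $i$ and the sum over $i$ in each simplex.

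Finally, choose in each $(n+1)$-simplex a point missed by the ends of the tracks, and expand a small ball around it onto the simplex. By the area formula, the expected weighted number of preimages of this point is at most $C$ times the weighted $(n+1)$-volume. We apply Lemma~\ref{select} once more, to these numbers and to the volumes of (ii).

The numbers $w(F_i)(S_\sigma)$ and $w(y_Q)(S_\sigma)$ are the degrees of the deformed tracks over $\sigma$, so they are bounded by the numbers of preimages. Points outside the cubes $Q$ do not contribute: their tracks are constant, except on a set of measure zero. The coefficients of $P_*w(y_Q)$ are bounded by the volumes of (ii). Now \eqref{lam} gives \eqref{lam2}. The argument of Lemma~\ref{expand}, applied to the deformed homotopy (iii), also gives
\begin{equation}
\label{rem}
P_*w(y_i)=w(u_i)+\sum_\sigma b_\sigma\,\partial\sigma,\qquad\sum_\sigma|b_\sigma|r_\sigma^j\lap1.
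\end{equation}

\smallskip\noindent
{\em Step 6: the fine family.} Discard the $v$ with $\lambda_i(v)=0$ for all $i$. Let each remaining $v$ with $r_v\geq c\eps$ form a group by itself; there are at most $R^C$ of them. Assign every other $v$ to a point of $E$ within distance $Cr_v$. Divide the vertices assigned to each point into groups on which $\sum_v\sum_i\lambda_i(v)\leq C\eta$, with this sum at least $\eta$ for all but one group. This produces $\lap R^k/\eta$ groups.

For a group $a$ put $z_a=\sum_{v\in a}\Pi_vy$, and let $p_a$ be the ancestor of height $\eps$ of one of its members. The $z_a$ are cocycles, because the $S_\sigma$ vanish on $W_j(T_0)$. For a group of the second kind, apply \eqref{pack} at its point of $E$ and then move the base point to $p_a$. This gives
$$
|z_a(e)|_{p_a}^j\leq C\sum_{v\in a}\lambda_i(v)+C\eps^j\qquad\text{if } y(e)=w(y_i).
$$
For a group of the first kind the last term is not needed. Since $\eps^jR^k/\eta\leq1$, the bounds in (F1) follow from \eqref{lam2}.

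The maps $S_\sigma$ occurring in $z_a$ are constant outside $B(p_a,C\eps)$. If $j=n$, take $L_a=L(p_a)$. Then (F2) holds because $\lip g\lap1$, and Lemma~\ref{sq} gives (F3) and the vanishing on $L_a$. If $j=n+1$, let $L_a$ consist of $M^{(n)}$ and the $(n+1)$-cells where $z_a=0$. Then (F2) holds because $z_a(e)\neq0$ forces $p_a$ to be within distance $C\eps$ of the image of $y_i$.

\smallskip\noindent
{\em Step 7: the remainder.} Put $y_0=P_*y$. Let $T_1$ be spanned by the vertices $v\in T$ with $D(v)\leq Cr_v$, for a large $C$. It is admissible and sparse, and $\overline{T_1}$ contains $P(Z)$ and the homotopies (iii).

Formula \eqref{rem} holds also for $j=n+1$, with $u_i$ constant. To see this, apply Lemma~\ref{expand} to the image of $P\circ y_i$ and the pair $(T_1)_{\geq\Lambda}\subset T_1$, and fill the top cycle in a complex $\langle F\rangle$. The coefficients are $0$ or $1$. There are $\lap s^{-j}$ simplices of height $s\geq c\eps$, and at most $C\#E$ of each smaller height.

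For both values of $j$, the simplices in \eqref{rem} lie in $T_1$, have height at most $C\Lambda$, and are within distance $Cr_\sigma$ of the image of $y_i$. Collect those of height less than $c\eps$ at the points of $E$ by \eqref{pack}, and move the base points to height $\eps$, as in Step 6. Then apply Lemma~\ref{tree} in $T_1$, to the heights between $\eps$ and $C\Lambda$, with an arbitrarily small exponent. This shows that $P_*w(y_i)$ has a representative of size $\lap1$ in $X_{T_1}$.
\end{proof}

A sparse complex may still contain arbitrarily small simplices. A second splitting removes them. Call $T$ {\em $N$-narrow} if there is a set $E\subset X_T$ with $\#E\leq N$ such that every vertex $v$ is within distance $Nr_v$ of $E$.

\begin{lemma}
\label{split2}
Let $T$ be $N$-narrow and $T_0=T_{\geq s_0}$, and let all constants depend on $N$. Then $y$ splits over $T_{\geq s}$ for some $s>0$ depending only on $N$, $R$ and $s_0$.
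\end{lemma}

\begin{proof}
There are at most $C$ vertices of each height. Hence every component of the complex spanned by the vertices of height at most $t$ has diameter at most $Ct$. Identify the vertices of height $t$ that lie in the same such component. This defines a simplicial map from $T$ to a graph, whose fibers over vertices have bounded combinatorial diameter. Mapping the graph back, we get a self-map of $T$ that factors through a graph and moves points a bounded combinatorial distance.

The carriers $\langle F\rangle$ give a chain homotopy from this map to the identity, with bounded coefficients and bounded displacement. Let $S_\sigma$ be the cochain giving the coefficient of $\sigma$ in this homotopy. Since $\partial T$ is finite, an element of $W_j(T)$ is determined by its simplicial $n$-cycle. As $n\geq2$, it follows that
$$
y=\sum_\sigma c_\sigma\,\partial\sigma,\qquad c_\sigma(e)=y(e)(S_\sigma),\qquad\sum_\sigma|c_\sigma(e)|r_\sigma^j\lap1.
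$$
The last bound follows from the area formula if $j=n$, and from $|c_\sigma|\leq1$ if $j=n+1$. Assign each $\sigma$ to a point of $E$ within distance $Cr_\sigma$. Let $y_0$ be the sum of the terms with $r_\sigma\geq s$. It has the required size by \eqref{pack}, applied for each point of $E$ at a vertex of the lowest simplex involved.

Consider the simplices with $r_\sigma<s$ assigned to one point of $E$. If $s$ is small, their $c_\sigma$ are cocycles, and their $S_\sigma$ are supported within distance $C\eps$ of a vertex $p$ of height $\eps$. If $j=n+1$, their sum has size at most $C\eps$ at $p$. We take it as one $z_a$, with $L_a$ as in Step 6 above.

If $j=n$, the $c_\sigma$ belong to the lattice of integer cocycles vanishing on $L(p)$. There are finitely many such lattices. Rounding in a basis, we write
$$
c_\sigma=2\eta^{-1}c'_\sigma+c''_\sigma,\qquad|c''_\sigma|\leq C(R),
$$
with $c'_\sigma,c''_\sigma$ in the same lattice. We take $\eta^{-1}$ copies of $z'=\sum2c'_\sigma\partial\sigma$ and one copy of $z''=\sum c''_\sigma\partial\sigma$, all with $p_a=p$ and $L_a=L(p)$. For small $s$, \eqref{pack} gives $|z'(e)|_p^n\lap\eta$ and $|z''(e)|_p\leq C\eps$. This is (F1). Condition (F2) holds because there are at most $N$ points $p$. Condition (F3) follows from Lemma~\ref{sq}, because $z'$ is even and $c''_\sigma\equiv c_\sigma$ modulo $2$.
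\end{proof}

\section{Proof of Theorem~\ref{ext}}

In this section {\em bounded} means bounded in terms of $n$ and the parameters $R,N,\theta$, independently of $f$ and $T$. For maps of $k$-spheres into $X=X_T^k$, we write
$$
[g]\equiv[g']\quad\text{at cost } t
$$
if $g$ is homotopic, with a bounded Lipschitz constant, to the sum of $g'$ and a bounded number of null maps $h_l$ with $\sum|h_l|^{k+1}\leq t$. The summands are joined by paths of bounded length, whose choice is irrelevant by Lemma~\ref{basic}(c). A bounded number of such relations can be added and substituted into one another, and their costs add. An identity among boundedly many spheres of bounded size, in $\pi_k$ of a polyhedron with boundedly many simplices, gives such a relation under any map to $X$ with a bounded Lipschitz constant.

By the induction hypothesis, a map on the $(n+1)$-skeleton of a cubical complex extends to the $k$-skeleton if its weak class vanishes on the boundary of every $(n+2)$-cell. The size of the extension on each cell is at most $C$ times its size on the boundary. We call this a {\em controlled extension}.

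\begin{lemma}
\label{replace}
Let $j=\min(k,n+1)$ and let $T_1\subset T$ be admissible. Suppose that $g:M\to X$ and $G:M^{(j)}\to X^k_{T_1}$ have bounded Lipschitz constants, agree on $M^{(j-1)}$, and satisfy $\diff(g,G)=0$. Then $G$ has a controlled extension $g':M\to X^k_{T_1}$, and $[g]\equiv[g']$ at cost
$$
C\sum_e\big(\lip(g|_e)+\lip(g'|_e)\big)^{k+1},
$$
where the sum is over the $k$-cells.
\end{lemma}

\begin{proof}
The weak class of $G$ on the boundary of an $(n+2)$-cell equals that of $g$, which is zero. So $g'$ exists. Starting with the constant homotopy on $M^{(j-1)}$, the induction hypothesis gives a controlled homotopy between $g$ and $g'$ on $M^{(k-1)}$. The difference $[g]-[g']$ is the sum of the null spheres $\partial(e\times[0,1])$ over the $k$-cells.
\end{proof}

\begin{lemma}
\label{sum}
Let $g,h:M\to X$ be Lipschitz, with $h$ equal to a point $p$ on a subcomplex $L\supset M^{(n-1)}$. There is a map $g\oplus h$, equal to $g$ on $L$, whose size on any other cell $e$ is at most
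$$
C\big(\lip(g|_e)+\lip(h|_e)+\dist(p,g(e))\big).
$$
If the data are bounded, then $[g\oplus h]\equiv[g]+[h]$ at no cost. If $j\in\{n,n+1\}$ and $L\supset M^{(j-1)}$, then $\diff(g\oplus h,g)=\diff(h,p)$ on $j$-cells. The construction applies also to maps on $M^{(n+1)}$. Changing $g$ or $h$ inside an $(n+1)$-cell changes $g\oplus h$ there by the same weak class.
\end{lemma}

\begin{proof}
Obtain $M_1$ and $M_2$ from $M$ by attaching cones over $M^{(n-1)}$ and $L$ respectively, with the apices as base points. For a cell $e$, let $M_i(e)$ consist of $e$ and the cones over its faces. All these complexes are $(n-1)$-connected.

Deform the inclusion $M\to M_2$, keeping each $e$ in $M_2(e)$, so that $L$ goes to the apex. Together with the inclusion in $M_1$ this gives a map $M\to M_1\times M_2$. Since $k\leq2n-2$, it deforms, cell by cell and relative to $L$, to a map $\varphi:M\to M_1\vee M_2$ with $\varphi(e)\subset M_1(e)\vee M_2(e)$. We can take $\varphi$ to be $C$-Lipschitz. Its class is the sum of the two inclusions, because $\pi_k(M_1\vee M_2)=\pi_k(M_1)\oplus\pi_k(M_2)$.

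Extend $g$ to $M_1$ by Lemma~\ref{basic}(c), sending the apex to $p$, and extend $h$ to $M_2$ by $p$. Put $g\oplus h=(g\vee h)\circ\varphi$. The extension of $g$ depends only on $g|_{M^{(n-1)}}$. The statements about weak classes hold because, for $e\not\subset L$, the map $\varphi|_e$ has degree one on each of the two copies of $e$.
\end{proof}

\begin{lemma}
\label{remove}
Let $\lip g\lap1$ and let $(z_a)$ be a fine family for $g$. There is a map $g':M\to X$ with $\lip g'\lap1$, equal to $g$ on $M^{(j-1)}$, such that $\diff(g',g)=\sum z_a$ and $[g']\equiv[g]$ at cost $\lap R^k$.
\end{lemma}

\begin{proof}
Choose a power of two $1\leq\rho\lap1$ that bounds the distances in (F2). The vertices $p_a$ and their ancestors of height at most $\rho$ form a forest. Below each of its vertices $v$ of height $\eps$, hang a binary tree of depth at most $C\log R$ whose leaves are the indices $a$ with $p_a=v$. The resulting forest has $\lap1$ generations, and each node has at most $C$ children. If a node $I$ is a vertex, let $p_I$ be this vertex and $r_I$ its height. For a node hung below $v$, let $p_I=v$ and $r_I=0$.

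Call $I$ {\em active} on a cell if the cell has a face of dimension at most $n+1$ that is not in $L_a$ for some leaf $a$ below $I$. The other cells form a subcomplex, which we use as $L$ in Lemma~\ref{sum}. All maps indexed by $I$ will equal $p_I$ on it.

Let $\zeta_I$ be the sum of the $z_a$ below $I$ if $j=n$, and the zero $n$-cochain if $j=n+1$. If $I$ is active on $e$, let $\alpha_I(e)$ be $r_I$ plus the maximum of $|\zeta_I|_{p_I}$ over the $n$-faces of $e$. Otherwise let $\alpha_I(e)=0$. Apply \eqref{pack} in the binary trees, and Lemma~\ref{tree} with an arbitrarily small exponent above them. By (F1) and (F2),
\begin{equation}
\label{alpha}
\sum_I\alpha_I(e)^{\dim e}\lap1\qquad\text{if }\dim e\in\{n,n+1\}.
\end{equation}
Choose $F_I:M^{(n+1)}\to X$, equal to $p_I$ on $M^{(n-1)}$, with $\diff(F_I,p_I)=\zeta_I$ and with size at most $C\alpha_I(e)$ on each cell $e$. If $k>n$, this uses the induction hypothesis and $\delta\zeta_I=0$. If $k=n$, put $h_I=F_I$.

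If $k>n$, we correct the $F_I$ by cochains $c_I\in C^{n+1}(M;W_{n+1}(T))$. First let $I=a$ be a leaf, and put $\lambda_a=\max_e|z_a(e)|_{p_a}$. If $j=n+1$, put $c_a=z_a$. If $j=n$ and $k=n+1$, let $c_a$ be $-w(F_a)$ on one active cell and zero elsewhere.

If $j=n$ and $k\geq n+2$, consider the cochain $o(e)=w(F_a|_{\partial e})$ on $(n+2)$-cells. Its value at $\beta$ is the obstruction to extending $\beta\circ F_a$. By Steenrod's theorem \cite{St}, this obstruction represents $\Sq^2$ of the cocycle $z_a(\cdot)(\beta)$, which is zero by (F3). Hence $o$ vanishes on all mod $2$ cycles of $(M,L_a)$. By linear algebra over $\Z_2$, we have $o=\delta c_a$, where $c_a$ vanishes on $L_a$ and each of its values is a sum of at most $CR^k$ values of $o$.

In all cases $|c_a(e)|_{p_a}\leq CR^k\lambda_a$. Also, by (F1),
\begin{equation}
\label{leaves}
\sum_a\lambda_a^{j+1}\lap\tau R^k.
\end{equation}

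Now let $I$ have children $I_1,I_2,\dots$. The map $p_I\oplus F_{I_1}\oplus F_{I_2}\oplus\cdots$ has the same weak classes as $F_I$ on $n$-cells. By the induction hypothesis, it is homotopic to a map $F_I'$ that equals $F_I$ on $M^{(n)}$, with control on each cell. Put $c_I=\diff(F_I',F_I)$. Then $|c_I(e)|_{p_I}\leq C\big(\alpha_I(e)+\sum_l\alpha_{I_l}(e)\big)$. If $j=n+1$, no homotopy is needed and $c_I=0$.

It follows from \eqref{alpha}, \eqref{leaves} and (F1) that $\sum_I|c_I(e)|_{p_I}^{n+1}\lap1$. Let $b_I$ be the sum of the cochains $c_{I'}$ over $I$ and its descendants. Applying \eqref{pack}, Lemma~\ref{tree} and (F2) again, we get
\begin{equation}
\label{bI}
\sum_I|b_I(e)|_{p_I}^{n+1}\lap1.
\end{equation}
Insert nearly optimal representatives of the $b_I(e)$ into $F_I$, and let $h_I$ be a controlled extension of the result. For a leaf, the extension exists and is null by the choice of $c_a$. For another node, we argue inductively from the leaves. The homotopy on $M^{(n)}$ used above deforms $p_I\oplus h_{I_1}\oplus h_{I_2}\oplus\cdots$ to a map whose difference from $F_I$ is $c_I+\sum_lb_{I_l}=b_I$. So $h_I$ exists by Lemma~\ref{replace}.

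For every $k$, Lemmas~\ref{replace} and~\ref{sum} now give $[h_I]\equiv\sum_l[h_{I_l}]$. By \eqref{alpha} and \eqref{bI}, the total cost of these relations is $\lap1$ for each $k$-cell, hence $\lap R^k$. The leaves are null maps with $|h_a|\leq CR^{k+1}\lambda_a$. By \eqref{leaves} and the choice of $\tau$, we have $\sum_a|h_a|^{k+1}\lap1$. Thus the sum of the $[h_I]$ over the roots is $\equiv0$ at cost $\lap R^k$.

Obtain $g'$ by adding these $h_I$ to $g$, one after another, by Lemma~\ref{sum}. At most $C$ roots are active on each cell, so $\lip g'\lap1$.
\end{proof}

For a map $f:\Sph^k\to X$ with $|f|\leq1$, let $T_f\subset T$ be spanned by the vertices $v$ within distance $Cr_v$ of its image. For large $C$, this complex is admissible and $f$ maps into $X^k_{T_f}$. It has at most $C(1+s^{-k})$ vertices of height $s$.

\begin{lemma}
\label{reduce}
Let $\theta>0$, and let $f:\Sph^k\to X$ be null, with $|f|\leq1$ and height at most $C$. Then $[f]\equiv[g]$ at cost $\theta$, where $g:\Sph^k\to X^k_{T_f}$ is null, $d(f,g)\leq\theta$, and both $|g|$ and $1/(r\circ g)$ are bounded.
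\end{lemma}

\begin{proof}
Replace $T$ by $T_f$. Dilate the domain and the target by $R$, so that $f:M\to X$ is $1$-Lipschitz. Let $T_0=T_{\geq1}$. By Lemma~\ref{basic}(c), there is a $C$-Lipschitz map $G:M^{(n)}\to X^k_{T_0}$ within distance $C$ of $f$. By the same lemma, after a $C$-Lipschitz homotopy we may assume that $f=G$ on $M^{(n-1)}$.

Split $\diff(f,G)=y_0+\sum z_a$ over a sparse $T_1$ by Lemma~\ref{split1}. Apply Lemma~\ref{remove} to the family $(-z_a)$ to obtain a map $f_1$. Insert representatives of the $y_0(e)$ into $G$ to obtain $G_1:M^{(n)}\to X^k_{T_1}$. Then $\diff(f_1,G_1)=0$.

If $k>n$, use the induction hypothesis in $T$ to deform $f_1$ so that it equals $G_1$ on $M^{(n)}$. Use it in $T_1$ to extend $G_1$ to $M^{(n+1)}$. Then repeat the preceding paragraph with $j=n+1$ and with $T_1$ in place of $T_0$.

In either case, Lemma~\ref{replace} gives a map $g_1:M\to X^k_{T_2}$, where $T_2$ is sparse, $\lip g_1\lap1$, and $[f]\equiv[g_1]$ at cost $\lap R^k$. In particular $g_1$ is null. The images of the vertices have moved by at most $C$. At the original scale, the cost and the distance $d(f,g_1)$ are therefore $\lap R^{-1}$. Fix $R$ so that both are at most $\theta/2$.

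The complex $T_2$ is sparse and contained in $T_f$, so it is $N$-narrow for some $N=N(R)$. Narrowness is invariant under dilations. Repeat the whole argument for $g_1$ and $T_2$, with a new grid size $R'$ and with Lemma~\ref{split2} in place of Lemma~\ref{split1}. The constants now depend on $R$, and we choose $R'$ so that the new cost and displacement are at most $\theta/2$. The resulting map takes values in $K((T_2)_{\geq s})$, with $s>0$ independent of $f$ and $T$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{model}]
By \eqref{small} we may assume that $f$ has height at most $C$. The map $g$ of Lemma~\ref{reduce} takes values in $K(J)^{(k)}$, where $J=\langle F\rangle\subset T$ is contractible and has boundedly many simplices. It is null-homotopic in $K(J)^{(k+1)}$. For $k\leq n+1$ this holds because $w(g)=0$, and for $k\geq n+2$ by Lemma~\ref{stable}. So $f$ is boundedly homotopic in $X_T^{k+1}$ to a sum of boundedly many null maps $h_l$ into $X_T^k$ with $\sum|h_l|^{k+1}\leq\theta$.

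Fix a small $\theta=\theta(n)$. Choose cubes $Q_l\subset[0,1]^{k+1}$ with disjoint doubles, whose sides $\ell_l\geq|h_l|$ are powers of $2$, are bounded below, and satisfy $\sum\ell_l^{k+1}\leq1/4$. Then $f$ has a $C$-Lipschitz extension to the complement of these cubes, given by the $1$-Lipschitz copy of $h_l$ on $\partial Q_l$. Repeat the construction in every $Q_l$ after rescaling, and continue. The Lipschitz constant does not grow, and the sides of the holes tend to zero. By completeness we obtain the extension.

If $k=n$, the homotopies of the first step factor through complexes of dimension $n$. Their image is therefore covered by $Cs^{-n}$ balls of radius $s$. The number of holes is bounded, so $\sum\ell_l^{n+1-\gamma}\leq1/2$ for some $\gamma=\gamma(n)\in(0,1]$. A hole of side less than $s$ is mapped within distance $Cs$ of the image of its boundary. Summing over the cubes of all generations with sides $\ell\geq s$, we cover the image by
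$$
C\sum(\ell/s)^n\leq C\sum(\ell/s)^{n+1-\gamma}\leq Cs^{\gamma-n-1}
$$
balls of radius $s$. The induction is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ext}]
We use induction on $k$. Spheres of dimension less than $n$ in $\Heis$ have extensions with comparable Lipschitz constants \cite{WY1}. The cells of $K(Y)$ have dimension at most $n$ or at least $n+3$. So, by the induction hypothesis, $v\mapsto x_v$ extends cell by cell to a $C$-Lipschitz retraction $\Phi:X_Y^k\to\Heis$. If $k\leq n+1$, then $X_Y^{k+1}=X_Y^k$, and we compose $\Phi$ with the extension from Proposition~\ref{model}.

Let $k\geq n+2$, $|f|\leq1$ and $0<\theta<1/2$. Take $g$ and the maps $h_l$ from Lemma~\ref{reduce}, with $T=Y$. We show that $g$ is a sum of boundaries of $(k+1)$-cells of small total cost. For a cellular chain $c$ of $K(Y)$ and a subcomplex $J\subset Y$, put
$$
\|c\|=\sum_e|c_e|r_e^{k+1},\qquad\|J\|=\sum_{\sigma\subset J}r_\sigma^{k+1},
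$$
where $r_e$ is the height of the simplex for which $e$ was attached. The degree over a $k$-cell of $K(Y)$ is additive and homotopy invariant, and it vanishes for $f$. The area formula gives $\|h_{l\#}[\Sph^k]\|\leq C|h_l|^{k+1}$. Hence the cycle $z=g_\#[\Sph^k]$ satisfies $\|z\|\leq C\theta$. Moreover, $g$ maps into $K(J_0)$ for a finite $J_0\subset T_f$ of height at most $C\theta$, and so $\|J_0\|\leq C\theta$.

\smallskip\noindent
{\em Step 1.} We deform $g$ within $K(J_0)$ into $K(J_0^{(k-2)})$; compare \cite[Proposition~9.7]{Dr}. We construct a map $\varphi$ on $K(J_0)^{(k)}$, equal to the identity on $J_0^{(n)}$, with
$$
\varphi(K(\sigma)^{(i)})\subset K(\sigma^{(i-2)})\qquad\text{for } n+2\leq i\leq k.
$$
Inductively, the boundary of an $i$-cell with $i\geq n+3$ is mapped into $K(\sigma^{(i-3)})$. The inclusion $\sigma^{(i-3)}\subset\sigma^{(i-2)}$ is null-homotopic. By Lemma~\ref{stable} and Freudenthal's theorem, the boundary contracts in $K(\sigma^{(i-2)})$, so $\varphi$ extends. It is homotopic to the inclusion because $\pi_i(K(\sigma))=0$ for $n+3\leq i\leq k$.

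\smallskip\noindent
{\em Step 2.} We find a complex $J_1$ of dimension at most $k-1$, with $\|J_1\|\leq C\theta\log(1/\theta)$, in which $J_0^{(k-2)}$ is null-homotopic. Let $J'=\langle J_0^{(0)}\rangle^{(k-1)}\subset T_f$. Its height is at most $C$, and $J_0^{(k-2)}$ is null-homotopic in it.

Extend $v\mapsto x_v$ to a map $\alpha:Y\to\Heis$ that is affine on simplices in exponential coordinates. Left translations and dilations are affine, so $\alpha(\sigma)$ has diameter at most $Cr_\sigma$. The $t$-neighborhood of an affine $i$-simplex in a fixed ball lies in its Euclidean $Ct$-neighborhood, and so has volume at most $Ct^{2n+1-i}$. Balls of radius $t$ have volume $ct^{2n+2}$. Thus for $\sigma\subset J'$ with $r_\sigma\geq\theta$, the set $\alpha(\sigma)$ is covered by $C(r_\sigma/\theta)^k$ balls of radius $\theta$.

Put $u(p)=\Theta(\alpha(p),\min(r(p),\theta))$, where $\Theta$ is the map for $Y$. The simplices meeting $u(J')$ form a complex of norm at most
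$$
C\sum_{s\leq\theta}s^{-k}s^{k+1}+C\sum_{\theta\leq s\leq C}s^{-k}(s/\theta)^k\theta^{k+1}\leq C\theta\log(1/\theta),
$$
where $s$ runs over the powers of $2$. On $J_0$, the map $u$ is homotopic to the identity within a combinatorial $C$-neighborhood of $J_0$. Let $J_1$ be the $(k-1)$-skeleton of the union of this neighborhood and that complex.

By Step 1 and Lemma~\ref{stable}, $\varphi\circ g$ is stably trivial in $K(J_1)$. Let $J$ be the union of $J_0\cup J_1$ and the $n$-skeleton of a complex $\langle F\rangle$ containing it. Then $K(J)$ is $(n-1)$-connected, so $g$ is null-homotopic in it. Thus $[g]=o(c)$ for a cellular $(k+1)$-chain $c$ in $K(J_0\cup J_1)$, where
$$
o:C_{k+1}(K(J))\to\pi_k(K(J)^{(k)})
$$
sends a cell to its attaching map. In particular $\partial c=z$.

\smallskip\noindent
{\em Step 3.} We reduce the coefficients of $c$. For a finite $(n-1)$-connected complex, the Hurewicz map has finite kernel and cokernel in degrees at most $2n-2$. So the chain complex of $(K(\sigma),\sigma^{(n)})$ is rationally exact in degrees at most $k$. By induction over the models, it has a rational chain contraction $H_0$ in these degrees, compatible with faces.

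For a $(k+1)$-cell $e$ of $K(\sigma)$, the chain $e-H_0\partial e$ is a rational cycle. A multiple of it is therefore killed by $o$, by the finiteness of the Hurewicz kernel for $K(\sigma)^{(k)}$. There are finitely many models. Hence there is an integer $b=b(n)\geq1$ such that $H=bH_0$ is integral and $o(be)=o(H\partial e)$ for all $e$.

Write $c=bc'+c''$ with $0\leq c''_e<b^2$ and with $c'$ divisible by $b$. Then $H\partial c'=H_0(z-\partial c'')$, so
$$
[g]=o(\tilde c),\qquad\tilde c=c''+H\partial c',\qquad\|\tilde c\|\leq C\|J_0\cup J_1\|+C\|z\|\leq C\theta\log(1/\theta).
$$
The complex $J$ has boundedly many simplices, and its heights are bounded below. So the coefficients of $\tilde c$ are bounded, and the identity is realized by a homotopy with a bounded Lipschitz constant.

Applying $\Phi$, we see that $f$ is boundedly homotopic in $\Heis$ to a sum of boundedly many spheres of total cost at most $C\theta\log(1/\theta)$. Fix a small $\theta$ and iterate as in the proof of Proposition~\ref{model}.
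\end{proof}

\begin{proof}[Proof of Corollary~\ref{tors}]
By Theorem~\ref{ext}, the homomorphism $w:\pi_j^{\lip}(\Heis)\to W_j(Y)$ is injective. The group $W_n(Y)$ is torsion free, and $2W_{n+1}(Y)=0$. The group $\pi_{n+1}^{\lip}(\Heis)$ is nonzero by \cite{H}.
\end{proof}

\section{Proof of Theorem~\ref{main}}

In view of Theorem~\ref{ext} and the results listed in the introduction, it remains to treat $k\geq2n-1$. Let $\cS$ be the realization of the simplicial set of Lipschitz singular simplices in $\Heis$. This is a Kan complex, so $\pi_k(\cS)=\pi_k^{\lip}(\Heis)$, and $\cS$ is $(n-1)$-connected.

\begin{lemma}
\label{wedge}
Every element of $\pi_k(\cS\vee\cS)$ is in the image of $\pi_k(\cS)$ under some map $\Psi:\cS\to\cS\vee\cS$.
\end{lemma}

\begin{proof}
The element is carried by $P\vee P$, where $P\subset\cS$ is a finite connected subcomplex containing the origin. Use coordinates $(x,p,u)\in\R^n\times\R^n\times\R$ in which the contact form is $du-p\cdot dx$. Let $\chi_0,\chi_1$ be smooth functions of $(x,u)$, supported in $\{|x|<a,\ |u|<a\}$, such that $\chi_0=1$ near the images of the simplices of $P$ and $\chi_1=1$ near the support of $\chi_0$. Put $\phi=\chi_0u$ and
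$$
\psi(x,p,u)=(\chi_1x,\ \phi_x+\phi_up,\ \phi).
$$
This map sends horizontal curves to horizontal curves. Near the support of $\chi_0$ this is the chain rule, and elsewhere the image lies in the horizontal plane $\{p=0,\ u=0\}$. Hence $\psi$ is locally Lipschitz. It fixes $P$ and is zero on $\{|u|\geq a\}$.

Let $t$ be the translation by $3a$ in the variable $u$. Let $\cS'\subset\cS$ consist of the simplices lying in $\{u<2a\}$ or in $\{u>a\}$. Then $\Psi=(\psi,\psi\circ t^{-1})$ maps $\cS'$ into $\cS\vee\cS\subset\cS\times\cS$. Barycentric subdivision shows that $H_*(\cS,\cS')=0$. Since $\cS\vee\cS$ is simply connected, $\Psi$ extends to $\cS$ by obstruction theory. Join $P$ to $tP$ by a path. The resulting map $P\vee P\to\cS$, followed by $\Psi$, is homotopic to the inclusion.
\end{proof}

Let $\cD$ be the set of $d\geq1$ for which the Hurewicz map $\pi_d(\Omega\cS)\to H_d(\Omega\cS;\Z_2)$ is nonzero. Since $\pi_d(\Omega\cS)=\pi_{d+1}(\cS)$, it suffices to show that $\cD$ contains every $d\geq2n-2$.

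By a theorem of Ganea \cite{Ga},
$$
\Omega(\cS\vee\cS)\simeq\Omega\cS\times\Omega\cS\times\Omega\Sigma(\Omega\cS\wedge\Omega\cS).
$$
So there is a map $\Omega\cS\wedge\Omega\cS\to\Omega(\cS\vee\cS)$ that is injective on mod $2$ homology. Together with Lemma~\ref{wedge}, this shows that
\begin{equation}
\label{smash}
d\in\cD\quad\text{if $H_d(\Omega\cS\wedge\Omega\cS;\Z_2)$ contains a nonzero spherical class.}
\end{equation}
By the K\"unneth formula, $\cD$ is closed under addition.

Let $\Sigma\subset\Heis$ be a smoothly embedded horizontal $n$-sphere \cite{BF,DHLT}. Its weak class takes the value $1$ on a map $\Sigma\to\Sph^n$ of degree one. So its class in $\pi_n(\cS)$ is not divisible by $2$, and $n-1\in\cD$.

Next we show that $n\in\cD$ if $n\geq3$. For $l\geq1$, let $\Sigma_l$ be a left translate of the dilate of $\Sigma$ by $l^{-1/n}$, within distance $Cl^{-1/n}$ of the origin. Generic translates are pairwise disjoint and miss the origin. Let $\eta_n$ generate $\pi_{n+1}(\Sph^n)$. Since $\sum l^{-(n+1)/n}<\infty$, packing cubes as in \eqref{pack} gives a Lipschitz map $\alpha:\Sph^{n+1}\to\Heis$ that is the infinite sum of the maps $\eta_n:\Sph^{n+1}\to\Sigma_l$.

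Suppose that the image of $\alpha$ in $H_{n+1}(\cS;\Z_2)$ is zero. By Whitehead's exact sequence
$$
\pi_n(\cS)\otimes\Z_2\to\pi_{n+1}(\cS)\to H_{n+1}(\cS)\to0,
$$
we have $[\alpha]=[y\circ\eta_n]+2[\alpha']$ for some Lipschitz maps $y:\Sph^n\to\Heis$ and $\alpha'$. Thus $w(\alpha)=w(y\circ\eta_n)$. Since $\sum\cH^n(\Sigma_l)=\infty$, some $\Sigma_l$ is not contained in $y(\Sph^n)$. On a thin set containing all these images, choose $\beta$ of degree one on this $\Sigma_l$, and constant on $y(\Sph^n)$ and on the other spheres. Then $w(\alpha)(\beta)\neq0=w(y\circ\eta_n)(\beta)$, a contradiction. By the homology suspension, the adjoint $\Sph^n\to\Omega\cS$ of $\alpha$ is also nonzero in mod $2$ homology. Hence $n\in\cD$.

Finally, let $n\geq4$. Let $\cK$ be an Eilenberg--MacLane complex $K(\Z_2,n)$ with $(n+1)$-skeleton $\Sph^n\cup_2e^{n+1}$, and let $\cK'$ be its $(2n-2)$-skeleton. By Corollary~\ref{tors}, $2[\alpha]=0$. By Theorem~\ref{ext}, $\pi_i(\Omega\cS)=0$ for $n+1\leq i\leq2n-3$. So the adjoint of $\alpha$ extends to $\cK'$. A cohomology class detecting it gives maps
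$$
\cK'\to\Omega\cS\to\cK
$$
whose composition is homotopic to the inclusion.

The complex $\cK'\wedge\cK'$ contains the $(3n-2)$-skeleton of $\cK\wedge\cK$. In degrees at most $3n-4$, the latter has the same homotopy and homology as the spectrum $\Sigma^{2n}H\Z_2\wedge H\Z_2$. This spectrum is a wedge of suspensions of $H\Z_2$, indexed by a basis of the Steenrod algebra, which is nonzero in every nonnegative degree. So for $2n\leq d\leq3n-4$ there is a $d$-sphere in $\cK'\wedge\cK'$ whose class in $H_d(\cK\wedge\cK;\Z_2)$ is nonzero. By \eqref{smash}, $d\in\cD$.

For every $n\geq2$, the set $\cD$ therefore contains the $n-1$ consecutive integers $2n-2,\dots,3n-4$. It also contains $n-1$ and is closed under addition, so it contains every $d\geq2n-2$.
\hfill $\Box$

\begin{thebibliography}{99}

\bibitem{AK} L. Ambrosio, B. Kirchheim, Rectifiable sets in metric and Banach spaces. {\em Math. Ann.} 318 (2000), 527--555.

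\bibitem{BF} Z. M. Balogh, K. S. F\"assler, Rectifiability and Lipschitz extensions into the Heisenberg group. {\em Math. Z.} 263 (2009), 673--683.

\bibitem{BM} M. G. Barratt, J. Milnor, An example of anomalous singular homology. {\em Proc. Amer. Math. Soc.} 13 (1962), 293--297.

\bibitem{BP} M. Bourdon, H. Pajot, Cohomologie $\ell_p$ et espaces de Besov. {\em J. Reine Angew. Math.} 558 (2003), 85--108.

\bibitem{BK} A. K. Bousfield, D. M. Kan, {\em Homotopy limits, completions and localizations.} Lecture Notes in Math. 304, Springer, 1972.

\bibitem{CDMW} G. R. Chambers, D. Dotterrer, F. Manin, S. Weinberger, Quantitative null-cobordism. {\em J. Amer. Math. Soc.} 31 (2018), 1165--1203.

\bibitem{DHLT} N. DeJarnette, P. Haj{\l}asz, A. Lukyanenko, J. T. Tyson, On the lack of density of Lipschitz mappings in Sobolev spaces with Heisenberg target. {\em Conform. Geom. Dyn.} 18 (2014), 119--156.

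\bibitem{Dr} A. N. Dranishnikov, Cohomological dimension theory of compact metric spaces. arXiv:math/0501523.

\bibitem{FF} H. Federer, W. H. Fleming, Normal and integral currents. {\em Ann. of Math.} 72 (1960), 458--520.

\bibitem{Ga} T. Ganea, A generalization of the homology and homotopy suspension. {\em Comment. Math. Helv.} 39 (1965), 295--322.

\bibitem{Gr} M. Gromov, Carnot--Carath\'eodory spaces seen from within. In: {\em Sub-Riemannian geometry}, Progr. Math. 144, Birkh\"auser, 1996, 79--323.

\bibitem{H} P. Haj{\l}asz, The $(n+1)$-Lipschitz homotopy group of the Heisenberg group $\Heis^n$. {\em Proc. Amer. Math. Soc.} 146 (2018), 1305--1308.

\bibitem{HMS} P. Haj{\l}asz, J. Mirra, A. Schikorra, H\"older continuous mappings, differential forms and the Heisenberg groups. arXiv:2503.11506.

\bibitem{HST} P. Haj{\l}asz, A. Schikorra, J. T. Tyson, Homotopy groups of spheres and Lipschitz homotopy groups of Heisenberg groups. {\em Geom. Funct. Anal.} 24 (2014), 245--268.

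\bibitem{HW} W. Hurewicz, H. Wallman, {\em Dimension theory.} Princeton University Press, 1941.

\bibitem{Ka} R. Kaufman, A singular map of a cube onto a square. {\em J. Differential Geom.} 14 (1979), 593--594.

\bibitem{Ma} V. Magnani, Unrectifiability and rigidity in stratified groups. {\em Arch. Math.} 83 (2004), 568--576.

\bibitem{St} N. E. Steenrod, Products of cocycles and extensions of mappings. {\em Ann. of Math.} 48 (1947), 290--320.

\bibitem{Wa} J. J. Walsh, Dimension, cohomological dimension, and cell-like mappings. In: {\em Shape theory and geometric topology}, Lecture Notes in Math. 870, Springer, 1981, 105--118.

\bibitem{WY1} S. Wenger, R. Young, Lipschitz extensions into jet space Carnot groups. {\em Math. Res. Lett.} 17 (2010), 1137--1149.

\bibitem{WY2} S. Wenger, R. Young, Lipschitz homotopy groups of the Heisenberg groups. {\em Geom. Funct. Anal.} 24 (2014), 387--402.

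\bibitem{Y} R. Young, Filling inequalities for nilpotent groups through approximations. {\em Groups Geom. Dyn.} 7 (2013), 977--1011.

\end{thebibliography}

\end{document}
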